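\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{definition}
\newtheorem{mdef}{Definition}[section]
\newtheorem{mnot}[mdef]{Notation}
\newtheorem*{mrem}{Remark}
\newtheorem*{mrems}{Remarks}
\theoremstyle{plain}
\newtheorem{mthm}[mdef]{Theorem}
\newtheorem*{mthmnum}{Theorem}
\newtheorem{mlem}[mdef]{Lemma}
\newtheorem{mprop}[mdef]{Proposition}
\newtheorem{mcor}[mdef]{Corollary}
\newtheorem{mcla}[mdef]{Claim}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\roi}{\mathcal{O}}
\newcommand{\GLt}{\mathrm{GL}_2}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\pri}{\mathfrak{p}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
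\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\ctp}{\mathbin{\widehat{\otimes}}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{The spectral halo for $\GLt$ over an arbitrary number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a number field and $p$ a prime that splits completely in $F$. We prove that over the boundary of weight space, the eigenvariety for $\GLt/F$ is a disjoint union of pieces that are finite over weight space, and that on each piece the slopes lie in explicit intervals which scale with the valuation of the weight. This `halo' decomposition was known for totally real $F$, by arguments that need a plentiful supply of classical forms. We show that it has a purely local cause. In particular, it holds for every admissible unitary Banach representation of $\GLt(\Qp)^g$, and in this setting every piece has a finite integral model satisfying a control theorem.
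\end{abstract}

\section*{Introduction}
\subsection*{Background}
Coleman and Mazur asked in \cite{CM98} whether the slope tends to zero as one moves along the eigencurve towards the boundary of weight space. The computations of Buzzard and Kilford in \cite{BK05} led to a more precise prediction, the \emph{halo conjecture} (see \cite{LWX17}, Conjecture 1.2). Its first two parts say that near the boundary, the eigencurve breaks up into pieces that are finite and flat over weight space, and that on each of these the slope is proportional to the valuation of the weight parameter.

Liu, Wan and Xiao proved this for definite quaternion algebras over $\Q$ in \cite{LWX17}, and Diao and Yao treated the eigencurve itself in \cite{DY23}. Over totally real fields, Johansson and Newton obtained the decomposition for one-dimensional partial eigenvarieties in \cite{JN19b}, and Ren and Zhao obtained it for the full eigenvariety in \cite{RZ22}, when $p$ is odd and splits completely. In all of these works, a lower bound for a Newton polygon is shown to be attained by counting classical automorphic forms and applying Atkin--Lehner theory to them.

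The situation is quite different when the field has a complex place. The cohomology is then spread over several degrees, most classical weights carry no cusp forms, and a family of eigenclasses can have only finitely many classical points (see \cite{CM09}). So there is nothing to count, and one cannot transfer the problem to a definite group by interpolating classical points. To my knowledge, the halo decomposition has not been established for any such field, even an imaginary quadratic one. In this paper we establish it for all number fields and all $p$. To state the results, we need the following.

\begin{mnot}\label{intronot}
\begin{itemize}
\item[(i)] Let $p$ be any prime. Put $q=p$ if $p$ is odd and $q=4$ if $p=2$, and write $\varphi=\varphi(q)=q(1-1/p)$.
\item[(ii)] Let $F$ be a number field, let $\mathbf G$ be $\GLt/F$ or an inner form of it, and let $\PP$ be a non-empty set of primes $\pri\mid p$ with $F_\pri=\Qp$ at which $\mathbf G$ is split. Fix a level away from $\PP$, and algebraic weights at the remaining primes above $p$, if there are any.
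\item[(iii)] Let $\W$ be the space of characters of the diagonal torus of $\GLt(\Zp)^\PP$. We write the component of a character at $\pri$ as $\mathrm{diag}(a,d)\mapsto\nu_\pri(ad)\kappa_\pri(d)$, and put $T_\pri=\kappa_\pri(\exp q)-1$. The \emph{boundary} $\W^\partial$ is the region where $v_p(T_\pri)<1$ for all $\pri\in\PP$.
\item[(iv)] Let $\E\to\W$ be the eigenvariety attached either to overconvergent cohomology, as in \cite{Han17}, or to completed cohomology in any degree, as in \cite{Eme06a}. In both cases we allow compact supports. Let $\E^\partial$ be the preimage of $\W^\partial$, and let $\alpha_\pri$ be the eigenvalue of $U_\pri$, normalised so that ordinary classes have slope $0$.
\item[(v)] A \emph{window} is a set of the form $\{k\}$ or $(k,k+1)$, where $k\geq0$ is an integer. For a tuple $\bw=(w_\pri)$ of windows, let $\E_\bw$ be the set of points of $\E^\partial$ at which
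\[v_p(\alpha_\pri)\in\varphi\, v_p(T_\pri)\cdot w_\pri\qquad\text{for all }\pri\in\PP.\]
\end{itemize}
\end{mnot}

Our main result is Theorem \ref{halo}:

\begin{mthmnum}
We have $\E^\partial=\coprod_\bw\E_\bw$ as rigid spaces, and each $\E_\bw$ is finite over $\W^\partial$.
\end{mthmnum}

For completed cohomology we prove more, namely that there is an analogue of Hida theory in every window. Each connected component of $\W^\partial$ is the generic fibre of an explicit complete local ring $\bR$. In Theorem \ref{control}, we show:

\begin{mthmnum}
Let $\Pi$ be an admissible unitary Banach representation of $\GLt(\Qp)^\PP$. For each $\bw$ there is a finite $\bR$-module $M_\bw$, whose fibre at any weight is dual to the part of the Jacquet module of $\Pi$ with that weight and with slopes in $\bw$. The number of generators of $M_\bw$ is bounded independently of $\bw$.
\end{mthmnum}

It follows that on a one-dimensional component of a piece, the ratio $v_p(\alpha_\pri)/v_p(T_\pri)$ takes only finitely many values close to the boundary (Corollary \ref{ratio}). We also deduce that over any number field in which $p$ splits completely, every family over the parallel weight line contains classical points of weight 2 (Corollary \ref{weighttwo}).

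\begin{mrems}
\begin{itemize}
\item[(i)] The first theorem contains new information even for totally real $F$, as in \cite{RZ22} the windows have length two and $p=2$ is excluded.
\item[(ii)] Some pieces may be empty. They need not be flat over $\W^\partial$, since $\E$ can have smaller dimension than $\W$. We make no claim about the third part of the halo conjecture, which concerns arithmetic progressions of slopes.
\end{itemize}
\end{mrems}

\subsection*{Summary of argument}
Consider a single prime, and put $K=\GLt(\Zp)$. To define $U_p$, one does not need a representation of $\GLt(\Qp)$. It is enough to have a $K$-module $M$ and a bijection $\tau$ of $M$ that is semilinear for conjugation by $\mathrm{diag}(p,1)$. We exploit this in three steps.
\begin{itemize}
\item[(i)] Since $\tau$ is not required to satisfy any relations, it lifts to a bijection of any finite free cover of $M$. This is close to the way Breuil and Pa\v{s}k\=unas extend group actions to injective envelopes in \cite{BP12}. Abstract projective modules with a group action are also the setting of the work of Liu, Truong, Xiao and Zhao in \cite{LTXZ23}.
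\item[(ii)] The free cover has no arithmetic meaning, but it has plenty of `classical forms'. We compute the determinant of $U_p$ on these directly, and find that its valuation does not depend on $\tau$. This replaces Atkin--Lehner theory, and the argument of \cite{LWX17} then shows that their lower bound is attained.
\item[(iii)] Attaining the bound means that a certain determinant over the residue field is non-zero. By Nakayama's lemma, the part of $M$ with slopes in a given window is then finitely generated over the Iwasawa algebra of the remaining primes. This part is defined intrinsically, so it still carries the group action at those primes, and we may repeat the process.
\end{itemize}
Working one prime at a time, with coefficients that are only partially overconvergent, is a device used by Williams for control theorems in \cite{Wil17}, and by Ren and Zhao in \cite{RZ22}. For overconvergent cohomology, we apply (i) and (ii) to the terms of a Borel--Serre complex.

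\subsection*{Structure}
Section \ref{secsetup} contains the definitions and the statement of the local finiteness theorem, which is proved in Section \ref{secproof}. In Section \ref{secbanach} we apply it to Banach representations, and hence to completed cohomology. Section \ref{secoc} recalls overconvergent cohomology, and Section \ref{secgap} completes the proof of the main theorem.

\section{Setup}\label{secsetup}

\begin{mnot}\label{setup} We fix the following.
\begin{itemize}
\item[(i)] The ring of integers $\roi$ of a finite extension of $\Qp$, with uniformiser $\varpi$ and residue field $\F$.
\item[(ii)] The group $K=\GLt(\Zp)$, and its subgroups $K_0$ and $I$ of matrices $\sm abcd$ with $p\mid c$ and $q\mid c$ respectively.
\item[(iii)] The monoid $\Sigma$ of matrices in $M_2(\Zp)$ with $q\mid c$, $d\in\Zp^\times$ and non-zero determinant. Put $\delta=\sm p001$ and $n_i=\sm 10{qi}1$, so that $I\delta I=\coprod_{i=0}^{p-1}I\delta n_i^{-1}$.
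\item[(iv)] The local domain $R=\roi[[S,T,T']]/(TT'-p)$, with characters $\kappa,\nu:\Zp^\times\to R^\times$ such that $\kappa(\exp q)=1+T$ and $\nu(\exp q)=1+S$. Their restrictions to the torsion subgroup are arbitrary but fixed. We put $\nu(p)=1$.
\item[(v)] The integers $\lambda_n=n-\lfloor n/p\rfloor$, for $n\geq0$.
\end{itemize}
\end{mnot}

For $k\geq0$, we have $\lambda_n\leq\varphi k$ if and only if $n\leq qk$, with equality only for $n=qk-1$ and $n=qk$. Moreover
\begin{equation}\label{hodgesum}
\sum_{n<qk}\lambda_n=\tfrac12q\varphi k^2.
\end{equation}

A \emph{weight} is a continuous $\roi$-algebra map $R\to\roi_L$, where $L$ is a finite extension of $\roi[1/p]$. We denote it simply by $\kappa$, and keep the names $S,T,T'$ for their images. Note that $0<v_p(T)<1$. The monoid $\Sigma$ acts on the right on continuous functions on $\Zp$ by
\[(f|\gamma)(z)=\nu(\det\gamma)\,\kappa(cz+d)\,f\left(\frac{az+b}{cz+d}\right).\]
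We use the following estimate of Liu, Wan and Xiao. They prove it with powers of the ideal $(p,T)$, which becomes $TR$ in $R$.

\begin{mprop}[\cite{LWX17}, Proposition 3.14]\label{lwx}
For $\gamma=\sm abcd\in\Sigma$, write $\binom zn|\gamma=\sum_mP_{m,n}\binom zm$. Then $P_{m,n}\in T^{\max(m-n,0)}R$. If $p\mid a$, then $P_{m,n}\in T^{\max(m-\lfloor n/p\rfloor,0)}R$.
\end{mprop}

Put $\beta_n=T^{\lfloor n/p\rfloor}\binom zn$. The proposition gives $\beta_n|\gamma=\sum_m\gamma_{mn}\beta_m$ with $\gamma_{mn}\in T^{\max(\lambda_m-\lambda_n,0)}R$, and with $\gamma_{mn}\in T^{\lambda_m}R$ if $p\mid a$. Hence $\Sigma$ acts continuously on the left on the profinite module
\[\D=\prod_{n\geq0}Re_n,\qquad \gamma e_m=\sum_n\gamma_{mn}e_n,\]
where we think of the $e_n$ as dual to the $\beta_n$, and
\begin{equation}\label{hodge}
\delta n_i^{-1}e_n\in T^{\lambda_n}\D.
\end{equation}
Similar modules appear in \cite{LWX17}, Section 5, and in \cite{JN19a}.

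\begin{mdef}
Let $\kappa$ be a weight and $W$ a Banach space over $L$. Let $\CC_\kappa(W)$ be the space of functions $\sum a_n\beta_n$ with $a_n\in W$ tending to $0$. For $0<\theta\leq1$, let $\CC^\theta_\kappa(W)$ be the Banach space of functions $\sum a_n\binom zn$ for which $\sup_n\|a_n\|\,|T|^{-\theta n}$ is finite. We omit $W$ when $W=L$.
\end{mdef}

We have $\CC^1_\kappa(W)\subset\CC_\kappa(W)\subset\CC^{1/p}_\kappa(W)$, and by Amice's theorem the union of the $\CC^\theta_\kappa(W)$ is the space of locally analytic functions.

\begin{mlem}\label{smoothing}
Every $\gamma\in\Sigma$ acts on $\CC^\theta_\kappa(W)$ with norm at most $1$. If $p\mid a$, then it maps $\CC^\theta_\kappa(W)$ to $\CC^{\min(p\theta,1)}_\kappa(W)$ with norm at most $1$.
\end{mlem}
\begin{proof}
This follows from Proposition \ref{lwx}, together with the inequalities $\theta n+\max(m-n,0)\geq\theta m$ and $\theta n+\max(m-n/p,0)\geq\min(p\theta,1)m$.
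\end{proof}

Now let $A$ be a complete local Noetherian $\roi$-algebra with residue field $\F$, and let $H$ be a $p$-adic analytic pro-$p$ group. In applications, $A$ accounts for the primes already dealt with, and $H$ for those still to come. Put $\Omega=(A\ctp_\roi R)[[H]]$. This is a local ring with residue field $\F$, and we write $\nn$ for its maximal ideal.

\begin{mdef}
A \emph{$\tau$-module} is a finitely generated right $A[[K\times H]]$-module $M$, together with an $A[[H]]$-linear homeomorphism $\tau:M\to M$ such that
\[\tau(m\gamma)=\tau(m)\,\delta\gamma\delta^{-1}\qquad\text{for all }\gamma\in K_0.\]
It is \emph{free} if $M$ is free over $A[[K\times H]]$.
\end{mdef}

If the action of $K$ extends to an action of $\GLt(\Qp)$ commuting with $A[[H]]$, we can take $\tau(m)=m\delta^{-1}$. For any $\tau$-module, the usual coset calculation shows that
\begin{equation}\label{defU}
U(m\otimes\mu)=\sum_{i=0}^{p-1}\tau(mn_i)\otimes\delta n_i^{-1}\mu
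\end{equation}
defines a continuous $\Omega$-linear operator on $M\ctp_I\D:=M\ctp_{\roi[[I]]}\D$. Dually, if $N$ is a space of functions stable under $\Sigma$, then $U$ acts on the space $\Hom_I(M,N)$ of continuous equivariant maps by
\[(U\Phi)(m)=\sum_i\Phi(\tau(mn_i))\,|\,\delta n_i^{-1}.\]

\begin{mdef}
For the window $w=(k,k+1)$, let $R_w=R[[X,X']]/(XX'-T^\varphi)$. For the window $w=\{k\}$, let $R_w$ be the profinite completion of the ring $R[X,X^{-1}]$. In both cases put $\alpha=T^{\varphi k}X\in R_w$. For a $\tau$-module $M$, define $M_w$ to be the quotient of
\[\big((M\ctp_I\D)\ctp_RR_w\big)\big/(U-\alpha)\]
by the closure of its $p$-power torsion.
\end{mdef}

To extend a weight to a continuous map $R_w\to\roi_L$ is the same as to choose $\alpha\in L$ with $v_p(\alpha)\in\varphi v_p(T)\cdot w$. The local result on which everything rests is the following.

\begin{mthm}\label{finiteness}
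Put $c_p=2(q+1)[K:I]$. Let $M$ be a $\tau$-module that is generated by $t$ elements over $A[[K\times H]]$. Then for every window $w$, the module $M_w$ is generated by $c_pt$ elements over $\Omega$.
\end{mthm}

\begin{mrem}
The group $H$ plays no part in the construction of $M_w$. So any continuous $A$-linear endomorphism of $M$ that commutes with $K$ and $\tau$ acts on $M_w$, whether or not it commutes with $H$.
\end{mrem}

\section{Proof of Theorem \ref{finiteness}}\label{secproof}

We divide the proof into three claims and a final calculation. The first claim reduces us to free $\tau$-modules. Its second part will not be needed until Section \ref{secoc}.

\begin{mcla}\label{lifting}
\begin{itemize}
\item[(i)] Let $M$ be a $\tau$-module, and $\pi:P\to M$ a surjection from a finite free $A[[K\times H]]$-module. Then $P$ can be made into a $\tau$-module in such a way that $\pi\tau=\tau\pi$.
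\item[(ii)] Let $f:C\to C'$ be a homotopy equivalence between bounded complexes of finitely generated projective modules over a semiperfect ring. If $C_j\cong C_j'$ for all $j$, then $f$ is homotopic to an isomorphism.
\end{itemize}
\end{mcla}
\begin{proof}
(i) The ring $\Lambda=A[[K_0\times H]]$ is semiperfect. Let $P'$ and $M'$ denote $P$ and $M$ with $\gamma\in K_0$ acting as $\delta\gamma\delta^{-1}$. Both $K_0$ and $\delta K_0\delta^{-1}$ have index $p+1$ in $K$, so $P$ and $P'$ are free $\Lambda$-modules of the same rank. Each of the surjections $\tau\pi:P\to M'$ and $\pi:P'\to M'$ is the direct sum of a projective cover of $M'$ and the zero map on a complement. The projective covers are isomorphic over $M'$, and the complements are then isomorphic by the Krull--Schmidt theorem. The resulting isomorphism $P\to P'$ is the required $\tau$.

(ii) Write each complex as the direct sum of a minimal complex and a contractible one. The component $f_0$ of $f$ between the minimal parts is a homotopy equivalence, and hence an isomorphism. By Krull--Schmidt, the contractible parts have isomorphic terms. Each term of a contractible complex is the direct sum of two consecutive modules of cycles. So by induction on the degree, the contractible parts have isomorphic modules of cycles, and are isomorphic as complexes. The sum of $f_0$ and such an isomorphism is homotopic to $f$.
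\end{proof}

Next we compute the determinant of $U$ on the `classical forms' of a free $\tau$-module.

\begin{mcla}\label{determinant}
Suppose that $A=\roi$ and $H=1$, and let $P$ be a free $\tau$-module, of rank $r$ over $\roi[[I]]$. Let $k\geq1$, and take a weight with $S=0$ and $\kappa(x)=x^{k-1}\psi(x)$, where $\psi$ has conductor $q^2$. Let $\CC^{\mathrm{cl}}$ be the space of functions that are polynomial of degree less than $k$ on each coset of $q\Zp$. Then $\Hom_I(P,\CC^{\mathrm{cl}})$ has dimension $rqk$, and the determinant of $U$ on it has valuation $rqk^2/2$.
\end{mcla}
\begin{proof}
The space $\CC^{\mathrm{cl}}$ is stable under $\Sigma$ and has dimension $qk$, which gives the first assertion. Consider the following subgroups of $I$:
\[J_0=\{q\mid b,\ q\mid c\},\qquad J_1=\delta^{-1}J_0\delta=\{\tfrac qp\mid b,\ pq\mid c\},\qquad J=\{\tfrac qp\mid b,\ q\mid c\}.\]
Both $J_0$ and $J_1$ have index $q$ in $I$ and index $p$ in $J$, and $\gamma\mapsto\psi(d)$ is a character of each of them. Let $V$ be the space of polynomials of degree less than $k$, with the action $f|\gamma=\nu(\det\gamma)(cz+d)^{k-1}f(\gamma z)$ of $K$ and $\delta$. The polynomials with integral coefficients form a $K$-stable lattice, and we measure all determinants with respect to the lattices that it induces.

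The group $I$ permutes the cosets of $q\Zp$ transitively, and $J_0$ is the stabiliser of $q\Zp$. Restriction to $q\Zp$ therefore identifies $\Hom_I(P,\CC^{\mathrm{cl}})$ with $\Hom_{J_0}(P,V\otimes\psi)$. The operator $U$ becomes the composite
\[\Hom_{J_0}(P,V\otimes\psi)\xrightarrow{\ \Theta\ }\Hom_{J_1}(P,V\otimes\psi)\xrightarrow{\ \mathrm{Tr}\ }\Hom_{J_0}(P,V\otimes\psi),\]
where $(\Theta\Phi)(m)=\Phi(\tau m)|\delta$ and $(\mathrm{Tr}\,\Phi)(m)=\sum_i\Phi(mn_i)|n_i^{-1}$.

Since $\tau$ is bijective, it takes a basis of $P$ over $\roi[[J_1]]$ to a basis over $\roi[[J_0]]$. In such bases, $\Theta$ is the sum of $rq$ copies of the map $z^j\mapsto p^jz^j$ on $V$. So $v_p(\det\Theta)=rqk(k-1)/2$.

The map $\mathrm{Tr}$ does not involve $\tau$, and is the sum of $rq/p$ copies of the corresponding map for the module $\roi[[J]]$. For this module, put $\Psi(\gamma)=\Phi(\gamma)|\gamma^{-1}$. Then $\Psi:J\to V$ transforms by $\psi$ under right translation by $J_1$, and $\mathrm{Tr}$ sends it to $\gamma\mapsto\sum_i\Psi(\gamma n_i)$. The $n_i$ represent $J/J_1$, and the matrices $u_j=\sm1{jq/p}01$, for $0\leq j<p$, represent $J/J_0$. Writing $b=jq/p$ and $c=qi$, we have
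\[n_i^{-1}u_jn_i=\begin{pmatrix}1+bc&b\\-bc^2&1-bc\end{pmatrix}\in J_1.\]
Hence $\Psi(u_jn_i)=\psi(1-ijq^2/p)\Psi(n_i)=\zeta^{ij}\Psi(n_i)$, where $\zeta$ is a primitive $p$th root of unity. The Vandermonde determinant $\det(\zeta^{ij})$ has valuation $p/2$, so
\[v_p(\det\mathrm{Tr})=\frac{rq}p\cdot k\cdot\frac p2=\frac{rqk}2.\]
Adding the two valuations gives the result.
\end{proof}

We return to general $A$ and $H$. Let $P$ be a free $\tau$-module, with basis $m_1,\dots,m_r$ over $A[[I\times H]]$. For an index $\iota=(j,n)$, put $\varepsilon_\iota=m_j\otimes e_n$ and $\lambda_\iota=\lambda_n$. Then $P\ctp_I\D=\prod_\iota\varepsilon_\iota\Omega$, and by (\ref{hodge}) we have
\begin{equation}\label{defb}
U\varepsilon_\iota=T^{\lambda_\iota}b_\iota,\qquad\text{where } b_\iota=\sum_i\tau(m_jn_i)\otimes T^{-\lambda_n}\delta n_i^{-1}e_n.
\end{equation}
Let $B$ be the matrix over $\Omega$ whose columns are the $b_\iota$, and $\overline B$ its reduction modulo $\nn$. Let $\mathcal I_k$ be the set of indices with $\lambda_\iota\leq\varphi k$, which has $r(qk+1)$ elements, and let $\overline B_k$ be the corresponding square submatrix of $\overline B$. Let $\Xi_k$ be the diagonal matrix indexed by $\mathcal I_k$ whose entry is $1$ if $\lambda_\iota=\varphi k$ and $0$ otherwise. Define
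\[f_k(X)=\det(X\Xi_k-\overline B_k)\in\F[X].\]
This has degree at most $2r$.

\begin{mcla}\label{nonzero}
For every $k\geq0$, the polynomial $f_k$ is non-zero.
\end{mcla}
\begin{proof}
As $f_0$ is monic, we assume $k\geq1$. The matrix $\overline B$ depends only on the free $\F[[K]]$-module $P\otimes_{A[[H]]}\F$, with its basis and its map $\tau$. Since $\tau$ is an isomorphism between free $\F[[K_0]]$-modules, all of this lifts to $\roi$. So we may assume that $A=\roi$ and $H=1$.

Specialise to a weight as in Claim \ref{determinant}, choosing $\psi$ so that $\kappa$ has the prescribed restriction to the torsion subgroup. As $\psi(\exp q)$ has order $q$, we have $v_p(T)=1/\varphi$. By (\ref{defb}), $U$ is compact on $\Hom_I(P,\CC_\kappa)$, and
\[\Delta(y):=\det(1-yT^{-\varphi k}U)=\sum_{\mathcal J}(-y)^{|\mathcal J|}\,T^{\sum_{\iota\in\mathcal J}(\lambda_\iota-\varphi k)}\det B_{\mathcal J},\]
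where $\mathcal J$ runs over the finite sets of indices and $B_{\mathcal J}$ is the principal submatrix. The exponent of $T$ is smallest precisely when $\{\iota:\lambda_\iota<\varphi k\}\subset\mathcal J\subset\mathcal I_k$. By (\ref{hodgesum}), its smallest value is $-e$, where $e=rq\varphi k^2/2$. So $T^e\Delta(y)$ has integral coefficients, and its reduction is $y^{|\mathcal I_k|}f_k(1/y)$. It thus suffices to show that the Gauss norm of $\Delta$ is at least $|T|^{-e}=p^{rqk^2/2}$.

This Gauss norm is $\prod\max(1,p^k|\alpha|)$, where $\alpha$ runs over the non-zero eigenvalues of $U$ with multiplicity. By Claim \ref{determinant}, $U$ is invertible on $\Hom_I(P,\CC^{\mathrm{cl}})$, so Lemma \ref{smoothing} shows that this space lies in $\Hom_I(P,\CC_\kappa)$. Its $rqk$ eigenvalues already contribute at least $p^{rqk^2}\cdot p^{-rqk^2/2}$ to the product, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finiteness}]
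By Claim \ref{lifting}(i), $M_w$ is a quotient of $P_w$ for a free $\tau$-module $P$ with $r=t[K:I]$. Put $N=P_w/P_w\nn$. By Nakayama's lemma for profinite modules, it is enough to prove that $\dim_\F N\leq2(q+1)r$.

The $\varepsilon_\iota$ generate $N$ topologically over $R_w\otimes_R\F$. In $P_w$ we have the relations
\begin{equation}\label{relation}
T^{\varphi k}X\varepsilon_\iota=T^{\lambda_\iota}b_\iota.
\end{equation}
As $T$ divides $p$, and we have killed the $p$-power torsion of the cokernel of $U-\alpha$, we may cancel powers of $T$ from (\ref{relation}) and from its multiples. This gives the following relations in $N$:
\begin{itemize}
\item[(a)] $b_\iota=0$ if $\lambda_\iota<\varphi k$, and $b_\iota=X\varepsilon_\iota$ if $\lambda_\iota=\varphi k$;
\item[(b)] $X\varepsilon_\iota=0$ if $\lambda_\iota>\varphi k$.
\end{itemize}
If $w=\{k\}$, then $X$ is a unit, so $N$ is a quotient of the cokernel of $X\Xi_k-\overline B_k$. By Claim \ref{nonzero}, this has dimension at most $\deg f_k\leq2r$.

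Suppose that $w=(k,k+1)$, so that $N$ is a module over $\F[[X,X']]/(XX')$. If we multiply (\ref{relation}) by $X'$ before cancelling, we also obtain:
\begin{itemize}
\item[(c)] $X'b_\iota=0$ if $\lambda_\iota<\varphi(k+1)$, and $X'b_\iota=\varepsilon_\iota$ if $\lambda_\iota=\varphi(k+1)$;
\item[(d)] $\varepsilon_\iota=0$ if $\lambda_\iota>\varphi(k+1)$.
\end{itemize}
By (d), the $\varepsilon_\iota$ with $\iota\in\mathcal I_{k+1}$ generate $N$. For $N/X'N$, we use relation (a) for the indices in $\mathcal I_k$, and (b) for the remaining $rq$ indices. These form a block triangular square matrix over $\F[[X]]$, with determinant $\pm X^{rq}f_k(X)$. So $\dim N/X'N\leq rq+2r$.

For $N/XN$, we use (a) for the indices in $\mathcal I_k$, and (c) for the others. Up to signs, the resulting matrix is obtained from $\Xi_{k+1}-X'\overline B_{k+1}$ by dividing the columns indexed by $\mathcal I_k$ by $X'$. Its determinant is $\pm (X')^{rq}f_{k+1}(1/X')$, a non-zero polynomial of degree at most $rq$. So $\dim N/XN\leq rq$. Finally, $XN$ is a quotient of $N/X'N$, and hence $\dim N\leq2(q+1)r$.
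\end{proof}

\section{Application to $\GLt\times\cdots\times\GLt$}\label{secbanach}

We now iterate Theorem \ref{finiteness}. It costs nothing to allow an extra commutative factor.

\begin{mnot}
Let $G=\GLt(\Qp)^g\times Z$, where $Z$ is a product of finitely many copies of $\Qp^\times$ (possibly none), and let $Z_1\subset Z$ be the corresponding product of copies of $1+q\Zp$. Let $\Pi$ be an admissible unitary Banach representation of $G$ over $\roi[1/p]$. Let $M$ be the $\roi$-dual of its unit ball, with the action $(m\gamma)(x)=m(\gamma x)$. By admissibility, $M$ is generated by a finite number $t$ of elements over $\roi[[K(q)^g\times Z_1]]$, where $K(q)$ is the principal congruence subgroup of level $q$.
\end{mnot}

In this section a weight also includes a character of $Z_1$. A connected component of $\W^\partial$ is then the generic fibre of
\[\bR=\roi[[Z_1]]\ctp R_1\ctp\cdots\ctp R_g,\]
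where each $R_j$ is as in Notation \ref{setup}(iv). We fix such a component. A subscript $j$ always refers to the $j$th factor.

\subsection{The control theorem}
Let $N_0=\sm10{q\Zp}1$. For a weight $\kappa:\bR\to\roi_L$, let $\Pi_\kappa$ be the space of locally analytic vectors of $\Pi\otimes L$ that are fixed by $N_0^g$ and have weight $\kappa$. It carries commuting operators $U_j=\sum_in_i\delta^{-1}$, of norm at most $1$. For a tuple of windows $\bw$, let $\Pi_\kappa^\bw$ be the sum of the finite-dimensional subspaces that are stable under all the $U_j$, and on which every eigenvalue of $U_j$ has valuation in $\varphi v_p(T_j)\cdot w_j$.

\begin{mthm}\label{control}
For each $\bw$ there is an $\bR$-module $M_\bw$, generated by $c_p^gt$ elements, with actions of the $U_j$ and of the centre of $G$, such that for every weight $\kappa:\bR\to\roi_L$ there is an equivariant isomorphism
\[\Hom_\bR(M_\bw,L)\cong\Pi_\kappa^\bw.\]
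In particular, $\dim\Pi_\kappa^\bw\leq c_p^gt$.
\end{mthm}
\begin{proof}
We first construct $M_\bw$. Put $A_j=\roi[[Z_1]]\ctp R_1\ctp\cdots\ctp R_j$ and $M^{(0)}=M$. Suppose that $M^{(j-1)}$ is generated by $c_p^{j-1}t$ elements over $A_{j-1}[[K(q)^{g-j+1}]]$, and has a compatible action of the factors $j,\dots,g$ of $G$. The $j$th factor makes it a $\tau$-module, with $A=A_{j-1}$ and $H=K(q)^{g-j}$. Put $M^{(j)}=(M^{(j-1)})_{w_j}$. By Theorem \ref{finiteness} and the remark after it, $M^{(j)}$ satisfies our hypothesis with $j$ increased by one. Define $M_\bw=M^{(g)}$. This is generated by $c_p^gt$ elements over $\bR$. It has a continuous action of $\bR_\bw=\roi[[Z_1]]\ctp R_{w_1}\ctp\cdots\ctp R_{w_g}$, and we let $U_j$ act as the element $\alpha_j$ of this ring.

Put $Q=M\ctp_{I^g}\D^{\ctp g}$. By construction, $M_\bw$ has the following property.
\begin{itemize}
\item[$(*)$] Let $V$ be a finite free $\roi_L$-module with a continuous action of $\bR_\bw$. Then continuous $\bR_\bw$-linear maps $M_\bw\to V$ correspond to continuous $\bR$-linear maps $Q\to V$ that carry each $U_j$ to $\alpha_j$.
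\end{itemize}

Next we describe the dual of $Q$. Write $u(z)=\sm1z01$. For $\gamma\in I$ we have
\[\gamma\,u(z)=u(\gamma z)\begin{pmatrix}\det\gamma/(cz+d)&0\\c&cz+d\end{pmatrix}.\]
So if $x\in\Pi\otimes L$ is fixed by $N_0^g$ and has weight $\kappa$, then $\Phi_x(m)(z)=m(u(z)x)$ defines an $(I^g\times Z_1)$-equivariant map from $M$ to the continuous functions on $\Zp^g$. Every continuous equivariant map arises from a unique $x$, which we recover by evaluating at $z=0$. Evaluating at $0$ also shows that $\Phi_{U_jx}=U_j\Phi_x$.

Let $x_n$, for $n\in\mathbb Z_{\geq0}^g$, be the Mahler coefficients of $z\mapsto u(z)x$. Then $x$ is locally analytic if and only if $\|x_n\|\prod_j|T_j|^{-\theta n_j}$ is bounded for some $\theta>0$. The space $Q_\kappa^*$ of continuous $\bR$-linear maps $Q\to L$ consists of those $x$ for which $x_n\prod_jT_j^{-\lfloor n_j/p\rfloor}$ tends to $0$. Thus $Q_\kappa^*\subset\Pi_\kappa$, and by Lemma \ref{smoothing} each element of $\Pi_\kappa$ is moved into $Q_\kappa^*$ by a power of $U_1\cdots U_g$. In particular, $\Pi_\kappa^\bw\subset Q_\kappa^*$.

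Now $M_\bw\otimes_\bR L$ is finite-dimensional. The eigenvalues of $\alpha_j$ on it come from continuous characters of $\bR_\bw$, so their valuations lie in $\varphi v_p(T_j)\cdot w_j$. It follows that $\bR_\bw$ acts on it through polynomials in the $\alpha_j$ over $L$, and hence that it is spanned by the image of $Q$. So restriction to $Q$ gives an injection $\Hom_\bR(M_\bw,L)\to\Pi_\kappa^\bw$.

For surjectivity, let $V'\subset\Pi_\kappa^\bw$ be finite-dimensional and stable under the $U_j$. The condition on eigenvalues says that the dual of $V'$ has a continuous action of $\bR_\bw$, with $\alpha_j$ acting as $U_j$. The evaluation map from $Q$ to this dual has compact image, so it takes values in an $\bR_\bw$-stable lattice. By $(*)$ it factors through $M_\bw$, and so $V'$ lies in the image of our injection.
\end{proof}

\subsection{The eigenvariety of $\Pi$}
Let $\E(\Pi)$ be the reduced support of Emerton's Jacquet module of $\Pi$, taken with respect to the lower triangular Borel subgroup. It is a closed analytic subspace of the space $\mathcal T$ of characters of the diagonal torus of $G$. Up to the normalising factor $p^{-1}$ in Emerton's Hecke operators, its points of weight $\kappa$ are the systems of eigenvalues for the $U_j$ and the centre that occur in $\Pi_\kappa$ with every $\alpha_j\neq0$ (see \cite{Eme06b}, Proposition 3.2.12, and \cite{Eme06a}, Section 2.3). Define $\E(\Pi)^\partial$ and $\E(\Pi)_\bw$ as in Notation \ref{intronot}.

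\begin{mcor}\label{banachhalo}
We have $\E(\Pi)^\partial=\coprod_\bw\E(\Pi)_\bw$, and each $\E(\Pi)_\bw$ is finite over $\W^\partial$.
\end{mcor}
\begin{proof}
We work over our fixed component of $\W^\partial$. Let $\mathbb T_\bw\subset\mathrm{End}_\bR(M_\bw)$ be the $\bR$-algebra generated by the $U_j$ and the centre of $G$. It is commutative and finite over $\bR$. So its generic fibre is finite over $\W^\partial$, and the image of this generic fibre in $\mathcal T|_{\W^\partial}$ is a closed analytic subspace that is finite over $\W^\partial$. As $M_\bw$ is a faithful $\mathbb T_\bw$-module, Theorem \ref{control} shows that the points of this image are exactly those of $\E(\Pi)_\bw$.

On the other hand, the conditions defining $\E(\Pi)_\bw$ cut out an admissible open subset of $\E(\Pi)^\partial$. Being both admissible open and Zariski closed, $\E(\Pi)_\bw$ is a union of connected components. Since the windows partition $[0,\infty)$, each point lies in exactly one $\E(\Pi)_\bw$.
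\end{proof}

\begin{mcor}\label{ratio}
Let $\mathcal X$ be a one-dimensional irreducible component of $\E(\Pi)_\bw$, and let $1\leq j\leq g$. There is an $\epsilon>0$ such that $v_p(\alpha_j)/v_p(T_j)$ takes only finitely many values at the points of $\mathcal X$ with $v_p(T_j)<\epsilon$.
\end{mcor}
\begin{proof}
The curve $\mathcal X$ lies in the image of the generic fibre of a quotient $\mathbb T$ of $\mathbb T_\bw$ that is a two-dimensional domain of characteristic $0$. By the Cohen structure theorem, $\mathbb T$ is finite over a subring $\roi[[y]]$. A non-zero element $f\in\mathbb T$ satisfies a monic polynomial over $\roi[[y]]$ with non-zero constant term. Apply Weierstrass preparation to its coefficients and consider its Newton polygon. We see that when $v_p(y)$ is small, $v_p(f)$ is given by one of finitely many affine functions of $v_p(y)$.

Take a sequence of points along which $v_p(T_j)\to0$. Then also $v_p(\alpha_j)\to0$, as $w_j$ is bounded. Moreover $v_p(y)\to0$, since $v_p(T_j)$ is bounded away from $0$ on each affinoid $v_p(y)\geq\eta>0$. So the affine functions giving $v_p(T_j)$ and $v_p(\alpha_j)$ eventually have constant term $0$, and the ratio eventually lies in a finite set that does not depend on the sequence.
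\end{proof}

\begin{mrem}
Nothing was assumed about the origin of $\Pi$. For example, take the ordinary part of the completed cohomology of $\mathrm{GL}_n/\Q$, in any degree, with respect to a parabolic subgroup whose blocks have size at most two. This is an admissible unitary representation of the Levi subgroup by \cite{Eme10}, Theorem 3.4.8, so the results of this section apply to it.
\end{mrem}

\section{Overconvergent cohomology over number fields}\label{secoc}

Overconvergent cohomology is a derived version of the Jacquet module, so Corollary \ref{banachhalo} does not apply to it directly. We instead work with the complex that computes it.

\subsection{Notation}
Let $\mathbf G$ and $\PP$ be as in Notation \ref{intronot}, and let $K'$ be the level away from $\PP$. Assume that $K'K^\PP$ is neat. Let $K_\infty^\circ$ be a maximal connected compact subgroup of $\mathbf G(F\otimes\mathbb R)$, and consider the orientable manifold
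\[Y=\mathbf G(F)\backslash\mathbf G(\mathbb A_F)/\mathbb R_{>0}K_\infty^\circ K'I^\PP.\]
The weights at the primes above $p$ outside $\PP$ give a local system of finite free $\roi$-modules, which we suppress from the notation.

For $\kappa\in\W$ and $s$ large, let $\A_\kappa^s=\widehat\bigotimes_\pri\A_{\kappa,\pri}^s$ be the Banach space of functions on $\Zp^\PP$ that are analytic on each coset of $p^s\Zp^\PP$, with the action of $\Sigma^\PP$ given by the formula of Section \ref{secsetup}. Let $\D_\kappa^s$ be its dual. Write $\h^*_?$ for cohomology with or without compact support. The eigenvariety $\E$ is constructed from these groups in \cite{Han17}, Section 4, following \cite{AS08}; see \cite{BW21} for partially overconvergent coefficients. We use only two of its properties.
\begin{itemize}
\item[(E1)] The points of $\E$ above $\kappa$ are the finite slope systems of Hecke eigenvalues in $\h_?^*(Y,\D_\kappa^s)$, for any large $s$.
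\item[(E2)] The weight and the function $\prod_\pri\alpha_\pri^{-1}$ define a finite map from $\E$ to a Fredholm hypersurface in $\W\times\mathbb A^1$.
\end{itemize}

\begin{mrem}
We use (E1) only to show that certain slopes do not occur, so the usual variations in the definitions do no harm. Shrinking $K'$ can only enlarge the set of eigenvalues. Dividing by the whole of the connected centre at infinity can only shrink it, by the Leray spectral sequence. For $p=2$, the operators $U_\pri$ at levels $2$ and $4$ are the two composites of a single pair of maps, so they have the same non-zero eigenvalues.
\end{mrem}

\subsection{The operators $U_\pri$ on chains}

\begin{mlem}\label{complex}
There is a bounded complex $C$ of finite free $\roi[[K^\PP]]$-modules such that, up to a change of grading, the homology of $C\otimes_{\roi[[I^\PP]]}\D_\kappa^s$ is $\h^*_?(Y,\D_\kappa^s)$. For each $\pri\in\PP$ there is a chain automorphism $\tau$ of $C$, commuting with $K^{\PP\setminus\{\pri\}}$, that makes each term into a free $\tau$-module for the factor at $\pri$, and for which (\ref{defU}) induces $U_\pri$.
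\end{mlem}
\begin{proof}
By Poincar\'e duality we may work with homology or Borel--Moore homology. As in \cite{AS08} and \cite{Han17}, Section 2.1, consider the Borel--Serre compactification with no level structure at $\PP$, where $\GLt(\Qp)^\PP$ is given the discrete topology. Take its singular chains, relative to the boundary in the Borel--Moore case. This is a complex of $\GLt(\Qp)^\PP$-modules that is free over $\roi[K^\PP]$, and on it $U_\pri$ is given by (\ref{defU}) with $\tau(m)=m\delta^{-1}$.

A finite triangulation at level $K'K^\PP$ gives a homotopy equivalence between this complex and a bounded complex of finite free $\roi[K^\PP]$-modules. Let $C$ be the extension of scalars of the latter to $\roi[[K^\PP]]$. Transporting the action of $\delta^{-1}$ gives a homotopy equivalence $C\to C'$ over $\roi[[K_0\times K^{\PP\setminus\{\pri\}}]]$, where $C'$ is $C$ with $\gamma\in K_0$ acting as $\delta\gamma\delta^{-1}$. The terms of $C$ and $C'$ are free of equal ranks, so by Claim \ref{lifting}(ii) this map is homotopic to an isomorphism $\tau$. Formula (\ref{defU}) makes sense for any semilinear map, and in particular for a homotopy. So homotopic choices of $\tau$ give homotopic operators, and the operator on homology is $U_\pri$.
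\end{proof}

The maps $\tau$ for different primes need not commute with each other, but we will only use one at a time.

\section{Gaps between slopes and the halo decomposition}\label{secgap}

\subsection{Gaps for free $\tau$-modules}

\begin{mprop}\label{gap}
Let $P$ be a free $\tau$-module with $A=\roi$, of rank $r$ over $\roi[[I\times H]]$. Let $\kappa:R\to\roi_L$ be a weight, and $W$ a unitary Banach representation of $H$ over $L$. Suppose that $\eta>0$ is such that every element of $\nn$ acts on $W$ with norm at most $p^{-\eta}$. If $k\geq0$ and $\alpha\in L$ satisfy
\[0<\big|v_p(\alpha)-\varphi k\,v_p(T)\big|<\frac\eta{4r+2},\]
then $\alpha-U$ is bijective on $\Hom_{I\times H}(P,\CC_\kappa(W))$.
\end{mprop}
\begin{proof}
Write $\alpha=T^{\varphi k}X$ with $X\in L$, and put $\xi=|v_p(X)|$. We view an element $\Phi$ of our space as a continuous $\Omega$-linear map $P\ctp_I\D\to W$, and so as a null sequence $(\Phi(\varepsilon_\iota))_\iota$ in $W$. Let $\mathcal L$ be the operator obtained from $\alpha-U$ by dividing the $\iota$th coordinate by $T^{\min(\lambda_\iota,\varphi k)}$. These exponents are bounded, so it suffices to show that $\mathcal L$ is invertible.

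Lift $\overline B$ to a matrix over $\roi$, with columns $b_\iota^0$, and define
\[(\mathcal L_0\Phi)(\varepsilon_\iota)=\begin{cases}-\Phi(b_\iota^0)&\text{if }\lambda_\iota<\varphi k,\\ X\Phi(\varepsilon_\iota)-\Phi(b_\iota^0)&\text{if }\lambda_\iota=\varphi k,\\ X\Phi(\varepsilon_\iota)&\text{if }\lambda_\iota>\varphi k.\end{cases}\]
By (\ref{defb}) and the hypothesis on $\nn$, we have $\|\mathcal L-\mathcal L_0\|\leq p^{\xi-\eta}$.

The operator $\mathcal L_0$ is block triangular, with off-diagonal block of norm at most $1$. One diagonal block is the scalar $X$. The other is a finite matrix over $L$ with determinant $f(X)$, where $f$ is a polynomial over $\roi$ of degree at most $2r$ lifting $f_k$. By Claim \ref{nonzero}, $f$ has a unit coefficient. As $0<2r\xi<\eta\leq v_p(\varpi)$, one of the terms with a unit coefficient strictly dominates all the other terms of $f(X)$, so $|f(X)|\geq p^{-2r\xi}$. The cofactors of the finite block have norm at most $p^{2r\xi}$. So $\mathcal L_0$ is invertible, with $\|\mathcal L_0^{-1}\|\leq p^{(4r+1)\xi}$. Hence
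\[\|\mathcal L_0^{-1}(\mathcal L-\mathcal L_0)\|\leq p^{(4r+2)\xi-\eta}<1,\]
and $\mathcal L$ is invertible.
\end{proof}

\subsection{Gaps for overconvergent cohomology}

\begin{mprop}\label{globalgap}
Let $\E$ be the eigenvariety of Section \ref{secoc}, and $\mathcal V\subset\W^\partial$ an affinoid. There is an $\epsilon>0$ such that at every point of $\E$ above $\mathcal V$, and for all $\pri\in\PP$ and $k\geq0$, we have
\[\big|v_p(\alpha_\pri)-\varphi k\,v_p(T_\pri)\big|\notin(0,\epsilon).\]
\end{mprop}
\begin{proof}
We may assume that $\mathcal V$ is connected. Fix $\pri$, and take $C$ and $\tau$ from Lemma \ref{complex}. The valuations of the parameters $S$, $T$ and $T'$ at $\pri$ are bounded away from $0$ on $\mathcal V$. Choose $s$ so large that for all $\kappa\in\mathcal V$, the module $\A_\kappa^s$ is defined and $\CC_\kappa\subset\A_{\kappa,\pri}^s$. Let $H=K(q)^{\PP\setminus\{\pri\}}$, and let $W$ be the completed tensor product of the factors of $\A_\kappa^s$ away from $\pri$.

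Some open normal subgroup of $H$, independent of $\kappa\in\mathcal V$, acts trivially on the unit ball of $W$ modulo $p$. So if $\mathfrak j$ is the augmentation ideal of $\roi[[H]]$, there is an $N$, independent of $\kappa$, such that $\mathfrak j^N$ acts with norm at most $p^{-1}$. For the equivalent norm
\[\|x\|'=\max_{0\leq i<N}\ \sup_{h\in\mathfrak j^i}\ p^{i/N}\|xh\|,\]
the ideal $\mathfrak j$ acts with norm at most $p^{-1/N}$. The hypothesis of Proposition \ref{gap} therefore holds with a single $\eta$ for all $\kappa\in\mathcal V$. Put $\epsilon=\eta/(4r+2)$, where $r$ is the largest rank of a term of $C$ over $\roi[[I\times H]]$.

Suppose that $0<|v_p(\alpha)-\varphi kv_p(T_\pri)|<\epsilon$. Then $\alpha-U$ is bijective on each $\Hom_{I\times H}(C_j,\CC_\kappa(W))$. This is a subspace of $\Hom_{I\times H}(C_j,\A_\kappa^s)$, and $U$ is nilpotent on the quotient by Lemma \ref{smoothing}. So $\alpha-U$ is bijective on $\Hom_{I\times H}(C_j,\A_\kappa^s)$. As it commutes with the finite group $I^{\PP\setminus\{\pri\}}/H$, it is also bijective on the invariants $\Hom_{I^\PP}(C_j,\A_\kappa^s)$, and hence on their dual $C_j\otimes_{\roi[[I^\PP]]}\D_\kappa^s$. So $\alpha$ is not an eigenvalue of $U_\pri$ on $\h_?^*(Y,\D_\kappa^s)$, and we conclude by (E1).
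\end{proof}

\subsection{Summary of results}

\begin{mthm}\label{halo}
Let $F$ be any number field and $p$ any prime, and let $\E$ be any of the eigenvarieties of Notation \ref{intronot}. Then $\E^\partial=\coprod_\bw\E_\bw$ as rigid spaces, and each $\E_\bw$ is finite over $\W^\partial$.
\end{mthm}
\begin{proof}
In each degree, completed cohomology is an admissible unitary Banach representation $\Pi$ of $\GLt(\Qp)^\PP$, and its eigenvariety is finite over $\E(\Pi)$, up to nilpotents (see \cite{Eme06a}, Section 2). So this case follows from Corollary \ref{banachhalo}.

For overconvergent cohomology, we work over an affinoid $\mathcal V\subset\W^\partial$. By Proposition \ref{globalgap}, the valuation of each function $\alpha_\pri T_\pri^{-\varphi k}$ lies in $(-\infty,-\epsilon]\cup\{0\}\cup[\epsilon,\infty)$ at every point of $\E|_{\mathcal V}$. The sign of this valuation is therefore constant on each connected component. So $\E_\bw|_{\mathcal V}$ is a union of connected components, which gives the decomposition.

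By (E2), the map $\E_\bw|_{\mathcal V}\to\mathcal V\times\mathbb A^1$ is finite. The slopes on $\E_\bw$ are bounded, so the image lies in the product of $\mathcal V$ and a closed disc. Hence $\E_\bw|_{\mathcal V}$ is affinoid, and it is finite over $\mathcal V\times\mathbb P^1$, so proper over $\mathcal V$. A proper map between affinoids is finite.
\end{proof}

In particular, on every connected component of $\E^\partial$ the slope $v_p(\alpha_\pri)$ tends to $0$ with $v_p(T_\pri)$. This is the analogue for $F$ of the behaviour that Coleman and Mazur asked about. We end with a consequence that is deduced over $\Q$ in the same way in \cite{LWX17}.

\begin{mcor}\label{weighttwo}
Suppose that $p$ splits completely in $F$, that $\PP$ contains all the primes above $p$, and that $\E$ is the eigenvariety of overconvergent cohomology. Let $\mathcal X\subset\E$ be a closed irreducible curve of non-constant weight that lies over the parallel weight line, on which every $\nu_\pri$ is trivial and $\kappa_\pri$ is independent of $\pri$. Then for each $k\geq2$, the curve $\mathcal X$ contains infinitely many classical points of parallel weight $k$.
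\end{mcor}
\begin{proof}
By (E2), $\mathcal X$ maps onto an irreducible component of a Fredholm hypersurface over one disc of the parallel weight line. Such a component has Zariski open image in the disc (see \cite{CM98}, Section 1.3), so $\mathcal X$ meets some $\E_\bw$. By Theorem \ref{halo}, $\mathcal X\cap\E_\bw$ is a curve that is finite over the boundary annulus of the disc, and so it maps onto this annulus.

The annulus contains weights $x^{k-2}\psi$ with $\psi$ of arbitrarily large conductor. As the conductor grows, $v_p(T_\pri)$ tends to $0$, and hence so do the slopes of the points of $\mathcal X\cap\E_\bw$ above these weights. Once the sum of the slopes is less than $k-1$, the point is classical by the small slope control theorem (\cite{Han17}, Theorem 3.2.5).
\end{proof}

\end{document}
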